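\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Stable vanishing of Massey products in Galois cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and let $\chi_1,\dots,\chi_n$ be mod-$p$ characters of an absolute Galois group $G_F$, with $\chi_i\cup\chi_{i+1}=0$ for all $i$. For $n\geq 4$ their Massey product need not even be defined. We prove that it nevertheless vanishes stably, for every $n$: the tensor $\chi_1\otimes\dots\otimes\chi_n$ is the leading term of a block unipotent representation of $G_F$. This holds over every field if $p=2$, over every field containing a primitive cube root of unity if $p=3$, and for all $p$ if $G_F$ is a pro-$p$ group. Hence it always holds after an extension of degree prime to $p$. We obtain restrictions of every order on the relations in absolute Galois groups. They exclude certain pro-$p$ groups whose cohomology is quadratic and whose Massey products vanish up to any prescribed length.
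\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a prime, $G_F$ is the absolute Galois group of a field $F$, and $H^i(G)=H^i(G,\F_p)$ for a profinite group $G$. Let $\chi_1,\dots,\chi_n\in H^1(G)$. Their Massey product is defined and contains zero exactly when the $\chi_i$ form the superdiagonal of a unipotent upper triangular representation of $G$. A necessary condition is
\begin{equation}\label{chain}
\chi_1\cup\chi_2=\chi_2\cup\chi_3=\dots=\chi_{n-1}\cup\chi_n=0.
\end{equation}
Matzri \cite{Ma} proved that for $n=3$ this condition is also sufficient in $G_F$, when $F$ contains a primitive $p$-th root of unity. Min\'a\v{c} and T\^an \cite{MT1,MT2} conjectured that in $G_F$ every defined Massey product of length $n\geq3$ contains zero. Behind the conjecture is the search for restrictions, of arbitrarily high order, on the relations in an absolute Galois group.

The aim of this paper is to prove such a restriction in every order. We allow the entries of the representation to be blocks, with $n+1$ identity blocks on the diagonal, the first and the last of size one. The superdiagonal blocks $A_1,\dots,A_n$ are then matrices of characters. We call their product $A_1\otimes\dots\otimes A_n\in H^1(G)^{\otimes n}$ the \emph{leading term} of the representation, and we say that $\langle\chi_1,\dots,\chi_n\rangle$ \emph{vanishes stably} if $\chi_1\otimes\dots\otimes\chi_n$ is a leading term. Our main result, Theorem \ref{Main}, is that for every $n$ and all nonzero $\chi_i\in H^1(G_F)$,
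\begin{equation}\label{goal}
\langle\chi_1,\dots,\chi_n\rangle\text{ vanishes stably}\iff \chi_i\cup\chi_{i+1}=0\text{ for all }i.
\end{equation}
For $p=2$ the field is arbitrary. For $p=3$ it must contain a primitive cube root of unity. For any $p$ the result holds if $G_F$ is a pro-$p$ group, and so it holds for the Sylow subgroups of all absolute Galois groups. Theorem \ref{forest} extends it from chains of relations to relations indexed by the edges of any forest.

For comparison, the following is known about Massey products in $G_F$.
\begin{enumerate}
\item Triple products were first treated by Hopkins and Wickelgren \cite{HoW}, for $p=2$ and number fields. They vanish whenever defined, for all $F$ and $p$ \cite{MT1,Ma,EM,MT2}.
\item For $p=2$, defined fourfold products vanish over number fields \cite{GMT} and, by Merkurjev and Scavia \cite{MS1}, over all fields.
\item For arbitrary $n$ the conjecture holds over number fields, by Harpaz and Wittenberg \cite{HaW}, and for certain special Galois groups \cite{PS,Qu}. Over general fields there are results for special sequences, such as Wickelgren's \cite{Wi} for certain sequences of the Kummer classes of $x$ and $1-x$.
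\item For $n=4$, condition (\ref{chain}) does not imply that the product is defined. See the appendix to \cite{GMT} for $p=2$, and \cite{MS2} for all $p$. Thus the larger blocks in (\ref{goal}) cannot be dispensed with.
\end{enumerate}
We know of no earlier vanishing theorem for arbitrary sequences of arbitrary length over general fields.

There is a dual way to read (\ref{goal}). Let $I$ be the augmentation ideal of $\F_p[[G_F]]$. The leading terms of length $n$ form the continuous dual of $I^n/I^{n+1}$. Positselski's Koszulity conjecture \cite{PV,Po} predicts that this space is cut out in $H^1(G_F)^{\otimes n}$ by the cup product alone; see also \cite{MPQT}. Our theorem confirms the prediction for all decomposable tensors. We do not prove it for all tensors, and we do not decide the conjecture of Min\'a\v{c} and T\^an, whose conclusion is stronger than ours. For $p\geq5$ we do not know whether the passage to a Sylow subgroup is necessary.

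The idea of the proof is to deform the whole sequence. Let $\chi_i$ be the Kummer class of $a_i\in F^\times$. If $a_{i+1}$ is a norm from $F(a_i^{1/p})$, then $a_{i+1}=R_i(a_i)$ for a rational function $R_i$ of degree at most $p/2$, all of whose values are such norms. Put
\[
u_1=t,\qquad u_{i+1}=R_i(u_i)\in F(t).
\]
These functions satisfy (\ref{chain}) over $F(t)$. Their degrees may be large, but they are compositions of maps of small degree, so in the cases above all their zeros and poles are rational. Galois therefore acts trivially on the mod-$p$ homology of the line with these points removed. This is enough to carry stable vanishing from a point where $u_1$ is a $p$-th power, and the statement is trivial, to the point $t=a_1$. The norm residue theorem is not used.

The functions on $G_F$ obtained in this way are mod-$p$ versions of iterated integrals on a punctured line, as in \cite{AI,Wo,Go}. Their use for Massey products, on $\PP^1\smallsetminus\{0,1,\infty\}$, is due to Wickelgren \cite{Wi}. Lemma \ref{product} is a variant of the theorem of Falk and Randell \cite{FR} on almost direct products, and the dimension count in Lemma \ref{ratfun} goes back to Bass and Tate \cite{BT}. The link between Massey products and the Zassenhaus filtration is studied in \cite{Ef}.

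The paper is arranged as follows. Section 2 defines stable vanishing, translates it into the language of polynomial functions, and exhibits groups for which it fails. Section 3 constructs polynomial functions on semidirect products. Section 4 shows that the fundamental group of a punctured line gives such a product. Section 5 constructs the rational functions, and Section 6 proves the main Theorem and draws its consequences.

\section{Massey products and stable vanishing}

This section concerns an arbitrary profinite group $G$. Homomorphisms, cochains and functions on $G$ are continuous.

\subsection{Background}
We identify $H^1(G)^{\otimes n}$ with the space of functions $G^n\to\F_p$ that are additive in each variable. For $n=2$ such a function is a $2$-cocycle, and $\chi\otimes\chi'$ represents $\chi\cup\chi'$. Let $\U_{n+1}$ be the group of unipotent upper triangular matrices of size $n+1$ over $\F_p$.

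\begin{thm}[Dwyer \cite{Dw}]
The Massey product $\langle\chi_1,\dots,\chi_n\rangle$ is defined and contains zero if and only if there is a homomorphism $G\to\U_{n+1}$ whose $(i,i+1)$-entry is $\chi_i$ for all $i$.
\end{thm}

Let $\mathbf d=(d_0,\dots,d_n)$ be positive integers with $d_0=d_n=1$. Write $\U(\mathbf d)$ for the group of block upper triangular matrices over $\F_p$ whose diagonal blocks are the identity matrices of sizes $d_0,\dots,d_n$. It is a $p$-group of nilpotency class $n$. For a homomorphism $\rho\colon G\to\U(\mathbf d)$, the $(i-1,i)$-block $A_i(g)$ of $\rho(g)$ is additive in $g$.

\begin{defn}
The \emph{leading term} of $\rho$ is the element
\[
(g_1,\dots,g_n)\longmapsto A_1(g_1)\cdots A_n(g_n)\in\F_p
\]
of $H^1(G)^{\otimes n}$. Let $L_n(G)$ be the set of all leading terms, and put $L_0(G)=\F_p$. We say that $\langle\chi_1,\dots,\chi_n\rangle$ \emph{vanishes stably} if $\chi_1\otimes\dots\otimes\chi_n\in L_n(G)$. The group $G$ has the \emph{stable vanishing property} if this holds for all $n$ and all sequences satisfying (\ref{chain}).
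\end{defn}

The blocks of $\rho$ show that the matric Massey product $\langle A_1,\dots,A_n\rangle$, in the sense of May \cite{May}, contains zero. Note that a homomorphism $G'\to G$ pulls $L_n(G)$ back into $L_n(G')$.

\subsection{Polynomial functions and unipotent representations}
Let $I_G$ be the augmentation ideal of the abstract group algebra $\F_p[G]$, with $I_G^0=\F_p[G]$. We extend functions $f\colon G\to\F_p$ linearly to $\F_p[G]$. Let $P_n(G)$ be the space of functions that vanish on $I_G^{n+1}$. For $f\in P_n(G)$ put
\[
\sigma_n(f)(g_1,\dots,g_n)=f\big((g_1-1)\cdots(g_n-1)\big).
\]
This is additive in each variable, because $gh-1\equiv(g-1)+(h-1)$ modulo $I_G^2$. The kernel of $\sigma_n$ is $P_{n-1}(G)$.

Let $Q_n(G)$ be the space of those $\omega\in H^1(G)^{\otimes n}$ such that, whenever all variables except two consecutive ones are fixed, the resulting $2$-cocycle is a coboundary. For nonzero $\chi_i$, the tensor $\chi_1\otimes\dots\otimes\chi_n$ lies in $Q_n(G)$ if and only if (\ref{chain}) holds.

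\begin{lem}\label{poly}
\begin{enumerate}
\item $L_n(G)=\sigma_n(P_n(G))$. In particular $L_n(G)$ is a vector space.
\item $L_n(G)\subseteq Q_n(G)$, with equality for $n=2$.
\item If the maximal pro-$p$ quotient of $G$ is free, then $L_n(G)=H^1(G)^{\otimes n}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\rho\colon G\to\U(\mathbf d)$ be given, and let $f$ be its upper right entry. A product of $n+1$ matrices $\rho(g_i)-1$ is zero. A product of $n$ of them has upper right entry $A_1(g_1)\cdots A_n(g_n)$. Hence $f\in P_n(G)$, and $\sigma_n(f)$ is the leading term of $\rho$.

Conversely, let $f\in P_n(G)$. Zero is the leading term of the trivial representation, so assume $\sigma_n(f)\neq0$. Let $G$ act on functions by $(gf)(x)=f(xg)$, and let $M=\F_p[G]f$. This space is finite dimensional, as $f$ is continuous. The function $(g_1-1)\cdots(g_n-1)f$ is constant, with value $\sigma_n(f)(g_1,\dots,g_n)$. Therefore
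\[
0\subsetneq I_G^nM\subsetneq\dots\subsetneq I_GM\subsetneq M,
\]
where $I_G^nM$ consists of the constants and $M/I_GM$ is spanned by $f$. Choose a basis adapted to this filtration, beginning with $1$ and ending with $f$. We get a representation with leading term $\sigma_n(f)$.

(2) Let $f\in P_n(G)$ and fix all variables except $g_i,g_{i+1}$. Define
\[
\varphi(g)=f\big((g_1-1)\cdots(g_{i-1}-1)(g-1)(g_{i+2}-1)\cdots(g_n-1)\big).
\]
Then $\sigma_n(f)(\dots,g,h,\dots)=\varphi(gh)-\varphi(g)-\varphi(h)$, which is a coboundary. For the converse let $\eta\in Q_2(G)$, say $\eta(g,h)=\varphi(gh)-\varphi(g)-\varphi(h)$. Then $\varphi(1)=0$ and $\eta(g,h)=\varphi((g-1)(h-1))$. The additivity of $\eta$ gives $\varphi(I_G^3)=0$.

(3) Given $\chi_1,\dots,\chi_n$, send each free generator $y$ to $1+\sum_i\chi_i(y)E_{i,i+1}\in\U_{n+1}$. Thus $L_n(G)$ contains all decomposable tensors, and we apply (1).
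\end{proof}

\subsection{Groups without the stable vanishing property}
The following groups show that the property does not follow from the quadraticity of $H^*(G)$ together with Massey vanishing in bounded length. Our conventions are $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$. Longer commutators are left normed, and $\gamma_i$ denotes the lower central series.

Fix $k\geq3$. In the free pro-$p$ group on $x_1,\dots,x_4$ put
\begin{gather*}
r_1=[x_1,x_3],\quad r_2=[x_1,x_4],\quad r_3=[x_2,x_3],\quad r_4=[x_2,x_4],\\
r_5=[x_1,x_2][x_3,x_4]^{-1}.
\end{gather*}
Let $Y_1$ be the free pro-$p$ group on $y_1,\dots,y_k$, and let $Y_2,\dots,Y_5$ be free pro-$p$ groups on $k+3$ new letters each. Let $w_j\in Y_j$ be the commutator of all the letters of $Y_j$, so that $w_1=[y_1,\dots,y_k]$. Define $\Gamma_k$ to be the pro-$p$ group generated by the $x_i$ and the $Y_j$, with the five relations $r_j=w_j$.

\begin{prop}\label{example}
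\begin{enumerate}
\item $H^*(\Gamma_k)$ is generated in degree one and defined by quadratic relations.
\item If $m<k$, then every sequence of length $m$ in $H^1(\Gamma_k)$ that satisfies (\ref{chain}) has a Massey product containing zero.
\item $\Gamma_k$ does not have the stable vanishing property.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Starting from the free group on the $x_i$, we obtain $\Gamma_k$ by amalgamating $Y_1,\dots,Y_5$ in turn, along $r_j=w_j$. The $r_j$ are part of a basis of $\gamma_2/\gamma_3$ of this free group, so $r_j$ is still nontrivial before the $j$-th step. Suppose the group reached before that step has cohomological dimension at most two. Then it is torsion free, and we amalgamate along a copy of $\Z_p$. A pro-$p$ amalgam along a procyclic subgroup is proper \cite{Ri}, so the Mayer--Vietoris sequence \cite[Proposition 9.2.13]{RZ} shows that the dimension stays at most two. Hence $H^i(\Gamma_k)=0$ for $i\geq3$.

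Write $H^1(\Gamma_k)=V\oplus V'$, where $V$ has the basis $\xi_1,\dots,\xi_4$ dual to the $x_i$, and $V'$ is dual to the remaining letters. The relators lie in $\gamma_2$, and cup products are determined by their classes modulo $\gamma_3$ \cite[Proposition 3.9.13]{NSW}. These are the classes of the $r_j$. It follows that $V'\cup H^1(\Gamma_k)=0$ and that the cup product identifies $H^2(\Gamma_k)$ with $\Lambda^2V/\langle e\rangle$, where $e=\xi_1\wedge\xi_2+\xi_3\wedge\xi_4$. Since $e\wedge V=\Lambda^3V$, these quadratic relations already force vanishing in degree three.

(2) Let $\chi_1,\dots,\chi_m$ satisfy (\ref{chain}), and let $\bar\chi_i$ be the component of $\chi_i$ in $V$. The form $e$ is not decomposable, so $\bar\chi_i\wedge\bar\chi_{i+1}=0$. On each maximal interval $B$ of indices with $\bar\chi_i\neq0$ we can thus write $\bar\chi_i=c_i\psi_B$. The matrices $J_B=1+\sum_{i\in B}c_iE_{i,i+1}\in\U_{m+1}$ commute with each other. Send $x_l$ to $\prod_BJ_B^{\psi_B(x_l)}$, lifting the exponents to $\Z$. Send any other letter $y$ to $1+\sum_i\chi_i(y)E_{i,i+1}$. The $r_j$ go to $1$ because the images of the $x_l$ commute. The $w_j$ go to $1$ because $\U_{m+1}$ has class $m<k$. This gives the required representation.

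(3) Let $\eta_i\in V'$ be dual to $y_i$. The sequence $\xi_4,\eta_1,\dots,\eta_k,\xi_2$ satisfies (\ref{chain}). Suppose that its tensor product is the leading term of $\rho$. We compute in the image of $\rho$, where $\gamma_{k+3}=1$ and so $w_2=\dots=w_5=1$. Put $z=[x_1,x_2]=[x_3,x_4]$ and $u=[z,x_3]$. Since $x_1^{x_3}=x_1w_1$ and $x_2^{x_3}=x_2$, we have
\[
z^{x_3}=[x_1w_1,x_2]=z^{w_1}[w_1,x_2],\qquad u=[z,w_1][w_1,x_2]\in\gamma_{k+1}.
\]
Since $z^{x_4}=z$ and $x_3^{x_4}=x_3z$, we have $u^{x_4}=[z,x_3z]=u^z$. Hence $[u,x_4]=[u,z]\in\gamma_{k+3}=1$. As $[z,w_1]$ is central, this gives $[y_1,\dots,y_k,x_2,x_4]=1$.

On the other hand, the upper right entry of this commutator is the value of the leading term on the Lie bracket $[y_1,\dots,y_k,x_2,x_4]$, expanded into monomials. That value is the coefficient of $x_4y_1\cdots y_kx_2$, which is $-1$. This is a contradiction.
\end{proof}

\section{Semidirect products}

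In this section $\Pi=G\ltimes N$ is a profinite semidirect product such that
\begin{equation}\label{almost}
\begin{gathered}
N\text{ is a free pro-$p$ group of finite rank, and}\\
G\text{ acts trivially on }H^1(N).
\end{gathered}
\end{equation}
We give a criterion for an element of $Q_n(\Pi)$ to be a leading term.

\subsection{Background}
As $N$ is finitely generated, its Frattini subgroup is the abstract subgroup $N^p[N,N]$ \cite[Corollary 1.20]{DDMS}. Hence $I_N/I_N^2$ is dual to $H^1(N)$, and $G$ acts trivially on it. It follows that $G$ acts trivially on every $I_N^j/I_N^{j+1}$. For $b\in I_N^j$ and $g\in G$ we therefore have, in $\F_p[\Pi]$,
\begin{equation}\label{comm}
b(g-1)=(g-1)b+g(b^g-b),\qquad b^g-b\in I_N^{j+1}.
\end{equation}
For $\omega\in H^1(\Pi)^{\otimes n}$ and $0\leq k\leq n$, let $\omega_k$ denote the restriction of $\omega$ to $G^k\times N^{n-k}$.

\begin{lem}\label{unique}
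If $\omega\in Q_n(\Pi)$ and $\omega_k=0$ for all $k$, then $\omega=0$.
\end{lem}

\begin{proof}
Let $g\in G$ and $\nu\in N$. By (\ref{comm}) we can write $\nu^g-\nu=\sum_lc_l(\nu_l-1)(\nu_l'-1)$ with $\nu_l,\nu_l'\in N$ and $c_l\in\F_p$, and then
\[
(\nu-1)(g-1)\equiv(g-1)(\nu-1)+\sum_lc_l(\nu_l-1)(\nu'_l-1)\pmod{I_\Pi^3}.
\]
Fix all variables of $\omega$ except two consecutive ones. By Lemma \ref{poly} the resulting function is $\sigma_2(\varphi)$ for some $\varphi\in P_2(\Pi)$. Applying $\varphi$ to the congruence, we get
\[
\omega(\dots,\nu,g,\dots)=\omega(\dots,g,\nu,\dots)+\sum_lc_l\,\omega(\dots,\nu_l,\nu_l',\dots).
\]
By additivity it suffices to evaluate $\omega$ on tuples whose entries are taken from $G$ or from $N$. The formula moves an entry from $G$ to the left, up to terms with fewer entries from $G$. Induction on the number of such entries shows that all the values are zero.
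\end{proof}

\subsection{Construction of polynomial functions on $\Pi$}

\begin{lem}\label{product}
Let $f_1\in P_k(G)$ and $f_2\in P_{n-k}(N)$, and define $f(g\nu)=f_1(g)f_2(\nu)$. Then $f\in P_n(\Pi)$. Moreover
\[
\sigma_n(f)_k=\sigma_k(f_1)\otimes\sigma_{n-k}(f_2),\qquad \sigma_n(f)_l=0\quad(l\neq k).
\]
\end{lem}

\begin{proof}
Put $J_m=\sum_{i+j=m}I_G^iI_N^j$, so that $J_0=\F_p[\Pi]$. For $\nu\in N$ we have $J_m\nu\subseteq J_m$ and $J_m(\nu-1)\subseteq J_{m+1}$. For $g\in G$ we have $J_m(g-1)\subseteq J_{m+1}$, by (\ref{comm}). The ideal $I_\Pi$ is spanned by the elements $(g-1)\nu+(\nu-1)$. Hence $J_mI_\Pi\subseteq J_{m+1}$, and $I_\Pi^m\subseteq J_m$ for all $m$.

If $a\in I_G^i$ and $b\in I_N^j$, then $f(ab)=f_1(a)f_2(b)$. This vanishes when $i>k$ or $j>n-k$. Taking $i+j=n+1$ shows that $f\in P_n(\Pi)$. Taking $i+j=n$ gives the formulas.
\end{proof}

\begin{prop}\label{criterion}
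Let $\omega\in Q_n(\Pi)$. Suppose that for all $k$ and all $\nu_{k+1},\dots,\nu_n\in N$, the function
\[
(g_1,\dots,g_k)\longmapsto\omega(g_1,\dots,g_k,\nu_{k+1},\dots,\nu_n)
\]
on $G^k$ belongs to $L_k(G)$. Then $\omega\in L_n(\Pi)$.
\end{prop}

\begin{proof}
Expand $\omega_k$ using the basis of $H^1(N)$ dual to a set of free generators. The hypothesis gives $\omega_k\in L_k(G)\otimes H^1(N)^{\otimes(n-k)}$. By Lemma \ref{poly}(1) and (3), $\omega_k$ is then a sum of terms $\sigma_k(f_1)\otimes\sigma_{n-k}(f_2)$. Add up the corresponding functions of Lemma \ref{product}, over all these terms and all $k$. We obtain $f\in P_n(\Pi)$ with $\sigma_n(f)_k=\omega_k$ for every $k$. Both $\sigma_n(f)$ and $\omega$ lie in $Q_n(\Pi)$, so they are equal by Lemma \ref{unique}.
\end{proof}

\section{Semidirect products and the punctured line}

In this section $F$ contains a primitive $p$-th root of unity $\zeta$. For a field $L\supseteq F$ and $a\in L^\times$, let $\chi_a\in H^1(G_L)$ be the Kummer character, given by $g(a^{1/p})=\zeta^{\chi_a(g)}a^{1/p}$.

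Let $D\subset\PP^1(F)$ be a finite set of rational points containing $\infty$, and put $U=\PP^1_F\smallsetminus D$. Let $\bar U$ be the base change of $U$ to a separable closure of $F$. The maximal pro-$p$ quotient $N$ of $\pi_1(\bar U)$ is free of rank $|D|-1$ \cite[XIII, Corollaire 2.12]{SGA}. Let $K$ be the kernel of $\pi_1(\bar U)\to N$, and put $\Pi=\pi_1(U)/K$. There is an exact sequence
\[
1\longrightarrow N\longrightarrow\Pi\longrightarrow G_F\longrightarrow1,
\]
and each point $x\in U(F)$ gives a section $s_x\colon G_F\to\Pi$.

The group $K$ has no nontrivial $p$-quotient. So the Kummer character of a unit $u$ on $U$ factors through $\Pi$. We denote it by $\chi_u\in H^1(\Pi)$. It satisfies $s_x^*\chi_u=\chi_{u(x)}$.

\begin{prop}\label{line}
\begin{enumerate}
\item For each $x\in U(F)$, the decomposition $\Pi=s_x(G_F)\ltimes N$ satisfies (\ref{almost}).
\item Let $u,u'$ be units on $U$. If $\chi_u\cup\chi_{u'}$ is zero in $H^2(G_{F(t)})$, then it is zero in $H^2(\Pi)$.
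\end{enumerate}
\end{prop}

\begin{proof}
(1) As $\Pic\bar U=0$, Kummer theory shows that $H^1(N)$ is spanned by the characters of the units $t-c$, for $c\in D\smallsetminus\{\infty\}$. Each $c$ is rational, so these characters extend to $\Pi$. Hence they are invariant under conjugation.

(2) Consider the maps
\[
H^2(\Pi)\longrightarrow H^2(\pi_1(U))\longrightarrow H^2_{\text{\rm\'et}}(U,\F_p)\longrightarrow H^2(G_{F(t)}).
\]
The first is injective because $H^1(K)=0$. The second is injective by the Hochschild--Serre sequence of the universal cover. Since $\Pic U=0$ and $\zeta\in F$, the third is the map $\Br(U)[p]\to\Br(F(t))[p]$. It is injective because $U$ is regular \cite[IV, Corollary 2.6]{Mi}.
\end{proof}

\section{Construction of the rational functions}

To use Section 4 we must lift relations $\chi_a\cup\chi_b=0$ from $F$ to $F(t)$, without creating zeros or poles at non-rational points. In this section we assume:
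\begin{equation}\label{star}
\begin{gathered}
F\text{ contains a primitive $p$-th root of unity, and every}\\
\text{polynomial over $F$ of degree at most $p/2$ splits over $F$.}
\end{gathered}
\end{equation}
The second requirement is empty for $p=2$ and $p=3$. Recall that $\chi_a\cup\chi_b=0$ over a field $L\supseteq F$ if and only if $b$ is a norm from $L[Y]/(Y^p-a)$ \cite[XIV, \S2]{Se}.

\begin{lem}\label{ratfun}
Let $a,b\in F^\times$ satisfy $\chi_a\neq0$ and $\chi_a\cup\chi_b=0$. There are polynomials $f^*,g^*\in F[X]$ of degree at most $p/2$, not vanishing at $a$, such that $R=f^*/g^*$ has the following properties.
\begin{enumerate}
\item $R(a)=b$.
\item If $L\supseteq F$ is a field and $u\in L^\times$ is not a root of $f^*g^*$, then $\chi_u\cup\chi_{R(u)}=0$ in $H^2(G_L)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E=F(\theta)$ with $\theta^p=a$, and write $b=N_{E/F}(\alpha)$. Put $d=\lfloor p/2\rfloor$. As $2(d+1)>p=[E:F]$, there are $f,g\in F[Y]$ of degree at most $d$, not both zero, with $f(\theta)=\alpha g(\theta)$. Since $d<p$, neither $f(\theta)$ nor $g(\theta)$ is zero. Define $f^*$ and $g^*$ by
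\[
f^*(Y^p)=\prod_{i=0}^{p-1}f(\zeta^iY),\qquad g^*(Y^p)=\prod_{i=0}^{p-1}g(\zeta^iY).
\]
They have the same degrees as $f$ and $g$. For $u\in L^\times$, the values $f^*(u)$ and $g^*(u)$ are the norms of $f(Y)$ and $g(Y)$ from $L[Y]/(Y^p-u)$. This proves (2), and taking $u=a$ proves (1).
\end{proof}

Call $u\in F(t)^\times$ \emph{split} if it is constant, or if every geometric point that $u$ maps into $\PP^1(F)$ lies in $\PP^1(F)$. The zeros and poles of a split function are rational, and a composition of split functions is split. By (\ref{star}), every rational function of degree at most $p/2$ is split.

\begin{prop}\label{lift}
Let $T$ be a finite forest, that is, a graph without cycles, and let $r$ be a vertex of $T$. For each vertex $v$ let $a_v\in F^\times\smallsetminus F^{\times p}$, and assume that $\chi_{a_v}\cup\chi_{a_w}=0$ for adjacent $v,w$. Then there are split functions $u_v\in F(t)^\times$ such that
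\begin{enumerate}
\item $u_r=t$;
\item $u_v$ is regular at $t=a_r$, and $u_v(a_r)=a_v$;
\item $\chi_{u_v}\cup\chi_{u_w}=0$ in $H^2(G_{F(t)})$ for adjacent $v,w$.
\end{enumerate}
\end{prop}

\begin{proof}
Outside the component of $r$, let $u_v$ be the constant $a_v$. On that component put $u_r=t$ and proceed by induction on the distance from $r$. A vertex $w\neq r$ has a unique neighbour $v$ closer to $r$. Apply Lemma \ref{ratfun} to $a_v,a_w$, and set $u_w=R(u_v)$. Since $u_v(a_r)=a_v$, the functions $f^*(u_v)$ and $g^*(u_v)$ are regular and nonzero at $a_r$. So $u_w$ is defined and $u_w(a_r)=R(a_v)=a_w$. It is split, being a composition of split functions, and (3) holds for the edge $vw$ by the lemma. Every edge of the component arises in this way.
\end{proof}

\section{Proof of the main Theorem}

We first treat an arbitrary forest $T$; the main Theorem is the case of a path. Let $\mathcal A_T$ be the graded associative $\F_p$-algebra with a generator $X_v$ of degree one for each vertex $v$, and with relations
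\[
X_vX_w=X_wX_v\qquad\text{for $v,w$ not adjacent.}
\]
If $p=2$ and $-1$ is not a square in $F$, we impose also the relations $X_v^2=0$.

For a profinite group $G$ and a family $\psi=(\psi_v)$ in $H^1(G)$, write $\psi(g)=\sum_v\psi_v(g)X_v$. A linear form $\lambda$ on the degree $n$ part of $\mathcal A_T$ then defines an element of $H^1(G)^{\otimes n}$:
\[
\omega_{\psi,\lambda}(g_1,\dots,g_n)=\lambda\big(\psi(g_1)\cdots\psi(g_n)\big).
\]

\begin{thm}\label{forest}
Let $F$ satisfy (\ref{star}), and let $T$ be a finite forest. Let $\psi_v\in H^1(G_F)$ satisfy $\psi_v\cup\psi_w=0$ for adjacent $v,w$. Then $\omega_{\psi,\lambda}\in L_n(G_F)$ for all $n$ and all $\lambda$.
\end{thm}

\begin{proof}
For finite $F$ this follows from Lemma \ref{poly}(3), so let $F$ be infinite. We use induction on the number of vertices, the empty forest being trivial. If $\psi_v=0$ for some $v$, then $\psi$ takes its values in the image of the natural map $\mathcal A_{T\smallsetminus v}\to\mathcal A_T$, and the induction hypothesis applies. Thus
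\begin{equation}\label{zero}
\text{the theorem holds for $T$ and every family with a zero member.}
\end{equation}

Now suppose that all $\psi_v=\chi_{a_v}$ are nonzero. Choose a vertex $r$, and take the functions $u_v$ of Proposition \ref{lift}. Let $D\subset\PP^1(F)$ consist of their zeros and poles; it contains $0$ and $\infty$. Form $U$ and $\Pi$ as in Section 4. Put $\Psi=(\chi_{u_v})$, a family in $H^1(\Pi)$, and $\Omega=\omega_{\Psi,\lambda}$.

We claim that $\Omega\in Q_n(\Pi)$. Fix all variables except two consecutive ones. The resulting $2$-cocycle has class
\[
\sum_{v,w}\mu(X_vX_w)\,\chi_{u_v}\cup\chi_{u_w}\in H^2(\Pi),
\]
for some linear form $\mu$ on the degree two part of $\mathcal A_T$. The terms with $v,w$ adjacent vanish, by Propositions \ref{lift}(3) and \ref{line}(2). The terms with $v\neq w$ not adjacent cancel in pairs, since the cup product is anticommutative. Consider finally $v=w$. If $p$ is odd, then $\chi_{u_v}\cup\chi_{u_v}=0$. If $p=2$ and $-1$ is a square, this product vanishes over $F(t)$, and hence in $H^2(\Pi)$. In the remaining case $X_v^2=0$. The claim follows.

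Since $F$ is infinite, there is a point $x\in F^{\times p}$ outside $D$. Identify $G_F$ with $s_x(G_F)$, so that $\Pi=G_F\ltimes N$ satisfies (\ref{almost}). The family $\psi'=s_x^*\Psi$ again has zero cup products along the edges of $T$, and $\psi'_r=\chi_x=0$. For $\nu_{k+1},\dots,\nu_n\in N$, define a linear form on the degree $k$ part of $\mathcal A_T$ by
\[
\lambda'(m)=\lambda\big(m\,\Psi(\nu_{k+1})\cdots\Psi(\nu_n)\big).
\]
Then for $g_1,\dots,g_k\in G_F$ we have
\[
\Omega(g_1,\dots,g_k,\nu_{k+1},\dots,\nu_n)=\omega_{\psi',\lambda'}(g_1,\dots,g_k).
\]
By (\ref{zero}) this function belongs to $L_k(G_F)$. Proposition \ref{criterion} now gives $\Omega\in L_n(\Pi)$.

Finally, the point $y=a_r$ lies in $U(F)$, and $s_y^*\Psi=\psi$ by Proposition \ref{lift}(2). Therefore $\omega_{\psi,\lambda}=s_y^*\Omega\in L_n(G_F)$.
\end{proof}

\begin{thm}\label{Main}
Let $F$ be a field. The group $G_F$ has the stable vanishing property in each of the following cases:
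\begin{enumerate}
\item $p=2$;
\item $p=3$ and $F$ contains a primitive cube root of unity;
\item $p$ is arbitrary and $G_F$ is a pro-$p$ group.
\end{enumerate}
For arbitrary $F$ and $p$, a sequence satisfying (\ref{chain}) has a stably vanishing Massey product over some finite extension of $F$ of degree prime to $p$.
\end{thm}

\begin{proof}
If $F$ has characteristic $p$, the maximal pro-$p$ quotient of $G_F$ is free \cite[Chapter VI, \S1]{NSW}, and Lemma \ref{poly}(3) applies. Assume the characteristic is not $p$. In cases (1) and (2), condition (\ref{star}) holds. In case (3), replace $F$ by its perfect closure, which does not change $G_F$. Every finite extension then has $p$-power degree, so (\ref{star}) holds again.

Let $\chi_1,\dots,\chi_n$ satisfy (\ref{chain}). Let $T$ be the path with vertices $1,\dots,n$, and put $\psi_i=\chi_i$. No defining relation of $\mathcal A_T$ involves a pair of consecutive letters of the word $X_1X_2\cdots X_n$. So the coefficient of this word is a well-defined linear form $\lambda$ on $\mathcal A_T$. We have $\omega_{\psi,\lambda}=\chi_1\otimes\dots\otimes\chi_n$, and Theorem \ref{forest} shows that this is a leading term.

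For the last assertion let $P$ be a Sylow pro-$p$ subgroup of $G_F$. It is an absolute Galois group. By case (3) there is $\rho\colon P\to\U(\mathbf d)$ whose leading term is the restriction of $\chi_1\otimes\dots\otimes\chi_n$. Choose an open normal subgroup $W$ of $G_F$ with $P\cap W\subseteq\ker\rho$, and extend $\rho$ to $PW$ by making it trivial on $W$. The index of $PW$ in $G_F$ is prime to $p$. As $H^1(PW)\to H^1(P)$ is injective, the extension has the required leading term.
\end{proof}

Together with Lemma \ref{poly}(2), this proves (\ref{goal}).

\begin{rem}
In cases (1)--(3), the size of the matrices can be bounded in terms of $n$ and $p$ alone. We may assume that the $\chi_i$ are nonzero and that $F$ is infinite and satisfies (\ref{star}). Root the path at $r=1$. Then $\deg u_i\leq\lfloor p/2\rfloor^{i-1}$, so $N$ has rank at most $s=2\sum_{i=0}^{n-1}\lfloor p/2\rfloor^i$. Since $\psi_1'=0$, we have $\Omega_k=0$ for $k\geq1$. The function produced by Proposition \ref{criterion} is thus of the form $g\nu\mapsto h(\nu)$ with $h\in P_n(N)$, and so are its right translates. The construction in Lemma \ref{poly}(1) therefore gives matrices of size at most $\dim P_n(N)\leq1+s+\dots+s^n$.
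\end{rem}

We end with three consequences. The first constructs Galois extensions of arbitrary nilpotency class from the vanishing of cup products alone. For $n=2$ it is the classical construction of Heisenberg extensions.

\begin{cor}
In cases (1)--(3) of Theorem \ref{Main}, let $\chi_1,\dots,\chi_n$ be linearly independent and satisfy (\ref{chain}). There is a finite Galois extension $L/F$, whose group is a $p$-group of class $n$ through which the $\chi_i$ factor, such that
\[
[\tau_1,\tau_2,\dots,\tau_n]\neq1
\]
for all $\tau_1,\dots,\tau_n\in\Gal(L/F)$ with $\chi_i(\tau_j)=\delta_{ij}$.
\end{cor}

\begin{proof}
Let $\rho$ have leading term $\chi_1\otimes\dots\otimes\chi_n$, and let $L$ be the fixed field of $\ker\rho$. The leading term factors through $\Gal(L/F)^n$, so each $\chi_i$ factors through $\Gal(L/F)$. The upper right entry of $\rho([\tau_1,\dots,\tau_n])$ is the coefficient of $\tau_1\cdots\tau_n$ in the corresponding Lie bracket, which is $1$.
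\end{proof}

\begin{cor}
In the situation of Theorem \ref{forest}, the assignment $g-1\mapsto\psi(g)$ extends to a homomorphism of graded algebras
\[
\gr\F_p[[G_F]]=\bigoplus_{n\geq0}I^n/I^{n+1}\longrightarrow\mathcal A_T.
\]
It is surjective if the $\psi_v$ are linearly independent.
\end{cor}

\begin{proof}
By Theorem \ref{forest} and Lemma \ref{poly}(1), each $\omega_{\psi,\lambda}$ is induced by a continuous linear form on $I^n/I^{n+1}$. Hence $(g_1-1)\cdots(g_n-1)\mapsto\psi(g_1)\cdots\psi(g_n)$ is well defined on $I^n/I^{n+1}$, and it is clearly multiplicative. If the $\psi_v$ are independent, the image contains every $X_v$.
\end{proof}

\begin{cor}
For every prime $p$ and every $k\geq3$, the group $\Gamma_k$ of Proposition \ref{example} is not isomorphic to a closed subgroup of an absolute Galois group. For $p=2$ it is not the maximal pro-$2$ quotient of any absolute Galois group.
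\end{cor}

\begin{proof}
A closed subgroup of an absolute Galois group is again one, so the first claim follows from Theorem \ref{Main}(3) and Proposition \ref{example}(3). The stable vanishing property passes from a group to its maximal pro-$p$ quotient, since cup products are compatible with inflation and $\U(\mathbf d)$ is a $p$-group. The second claim thus follows from Theorem \ref{Main}(1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AI} G. Anderson and Y. Ihara, \emph{Pro-$l$ branched coverings of $\mathbf P^1$ and higher circular $l$-units}, Ann. of Math. 128 (1988).

\bibitem{BT} H. Bass and J. Tate, \emph{The Milnor ring of a global field}, in: Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973.

\bibitem{DDMS} J. D. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{Dw} W. G. Dwyer, \emph{Homology, Massey products and maps between groups}, J. Pure Appl. Algebra 6 (1975).

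\bibitem{Ef} I. Efrat, \emph{The Zassenhaus filtration, Massey products, and representations of profinite groups}, Adv. Math. 263 (2014).

\bibitem{EM} I. Efrat and E. Matzri, \emph{Triple Massey products and absolute Galois groups}, J. Eur. Math. Soc. 19 (2017).

\bibitem{FR} M. Falk and R. Randell, \emph{The lower central series of a fiber-type arrangement}, Invent. Math. 82 (1985).

\bibitem{Go} A. B. Goncharov, \emph{Multiple polylogarithms and mixed Tate motives}, arXiv:math/0103059.

\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{GMT} P. Guillot, J. Min\'a\v{c} and A. Topaz, \emph{Four-fold Massey products in Galois cohomology}, with an appendix by O. Wittenberg, Compos. Math. 154 (2018).

\bibitem{HaW} Y. Harpaz and O. Wittenberg, \emph{The Massey vanishing conjecture for number fields}, Duke Math. J. 172 (2023).

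\bibitem{HoW} M. Hopkins and K. Wickelgren, \emph{Splitting varieties for triple Massey products}, J. Pure Appl. Algebra 219 (2015).

\bibitem{Ma} E. Matzri, \emph{Triple Massey products in Galois cohomology}, arXiv preprint, November 2014.

\bibitem{May} J. P. May, \emph{Matric Massey products}, J. Algebra 12 (1969).

\bibitem{MS1} A. Merkurjev and F. Scavia, \emph{The Massey vanishing conjecture for fourfold Massey products modulo $2$}, Ann. Sci. \'Ec. Norm. Sup\'er.; arXiv:2301.09290.

\bibitem{MS2} A. Merkurjev and F. Scavia, \emph{Non-formality of Galois cohomology modulo all primes}, Compos. Math. 161 (2025).

\bibitem{Mi} J. S. Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

\bibitem{MPQT} J. Min\'a\v{c}, F. W. Pasini, C. Quadrelli and N. D. T\^an, \emph{Koszul algebras and quadratic duals in Galois cohomology}, Adv. Math. 380 (2021).

\bibitem{MT1} J. Min\'a\v{c} and N. D. T\^an, \emph{Triple Massey products and Galois theory}, J. Eur. Math. Soc. 19 (2017).

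\bibitem{MT2} J. Min\'a\v{c} and N. D. T\^an, \emph{Triple Massey products vanish over all fields}, J. London Math. Soc. 94 (2016).

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem{PS} A. P\'al and E. Szab\'o, \emph{The strong Massey vanishing conjecture for fields with virtual cohomological dimension at most $1$}, arXiv:1811.06192.

\bibitem{Po} L. Positselski, \emph{Galois cohomology of a number field is Koszul}, J. Number Theory 145 (2014).

\bibitem{PV} L. Positselski and A. Vishik, \emph{Koszul duality and Galois cohomology}, Math. Res. Lett. 2 (1995).

\bibitem{Qu} C. Quadrelli, \emph{Massey products in Galois cohomology and the Elementary Type Conjecture}, J. Number Theory 258 (2024).

\bibitem{Ri} L. Ribes, \emph{On amalgamated products of profinite groups}, Math. Z. 123 (1971).

\bibitem{RZ} L. Ribes and P. Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, 2010.

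\bibitem{Se} J.-P. Serre, \emph{Local fields}, Springer, 1979.

\bibitem{Wi} K. Wickelgren, \emph{$n$-nilpotent obstructions to $\pi_1$ sections of $\PP^1-\{0,1,\infty\}$ and Massey products}, Adv. Stud. Pure Math. 63 (2012).

\bibitem{Wo} Z. Wojtkowiak, \emph{On $l$-adic iterated integrals, I}, Nagoya Math. J. 176 (2004).

\end{thebibliography}

\end{document}
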